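\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Levinson's method without a mollifier]
{Levinson's method without a mollifier and zeros of $\zeta'$ near the critical line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show unconditionally that $\min(1,T^{1-2\beta'})$ has average at most
$0.1846$ over the zeros $\beta'+i\gamma'$ of the derivative of the Riemann
zeta function up to a large height $T$. This gives explicit bounds for the
number of those zeros near the critical line, and for the loss they cause in
Levinson's method. With no mollifier, the proportion of simple critical zeros
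of $\zeta$ found by that method rises from $5/12$ to more than $63\%$.
\end{abstract}

\maketitle

\section{Introduction}

Zeros of $\zeta'$ that lie just to the right of the critical line enter two
basic questions about the zeta function.

The first is the spacing of its zeros. Farmer and Ki~\cite{FK}, and later
Radziwi{\l}{\l}~\cite{R}, showed on the Riemann hypothesis (RH) that an
abundance of such zeros forces small gaps between zeros of $\zeta$. These in
turn give lower bounds for class numbers~\cite{CI}. The second is the number of
zeros on the critical line. Levinson's method~\cite{L}, which after~\cite{C}
and~\cite{PRZZ} gives a proportion slightly above $5/12$, counts the zeros of
$\zeta'$ to the left of $\sigma=\frac12+a/\log T$. Those to the right of
$\sigma=\frac12$ are counted by mistake. Due\~nez et al.~\cite[\S2]{Due} ask
how large this loss is.

No unproved hypothesis is used in this paper. List the zeros
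$\beta_j'+i\gamma_j'$ of $\zeta'$ with $\gamma_j'>0$ by increasing ordinate,
with multiplicity, and put
\begin{equation}
\lambda_j'=(\beta_j'-\tfrac12)\log\gamma_j',
\qquad
m^+(a)=\limsup_{J\to\infty}\frac1J\,\#\{j\le J:\lambda_j'\le a\}.
\end{equation}
A positive proportion of the $\lambda_j'$ are bounded above. This is due to
Soundararajan~\cite{S} on RH and to Zhang~\cite{Z} in general. In the opposite
direction, Conrey and Ghosh~\cite{CG} proved $m^+(a)<1$ for every $a$.
Lester~\cite{Le} obtained an asymptotic formula further from the line.

Write $N(T)$ and $N_1(T)$ for the numbers of zeros of $\zeta$ and $\zeta'$ with
ordinate in $(0,T]$. Write $N^-(T)$ and $N_1^-(T)$ for the numbers of these in
$0<\sigma<\frac12$. We will use the following counts.

\begin{theorem}[Berndt~\cite{B}; Levinson and Montgomery~\cite{LM}]\label{t:LM}
For $T\ge2$,
\[
N_1(T)=\frac{T}{2\pi}\log\frac{T}{4\pi e}+O(\log T),
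\qquad
N_1^-(T)=N^-(T)+O(\log T).
\]
\end{theorem}

Levinson's method bounds the average of $\max(a-\lambda_j',0)$ by Littlewood's
lemma and a mollified second moment. No available mollifier is perfect, so the
bound stays away from $0$ as $a\to0$. One is therefore forced to take $a$ of
moderate size, and that creates the loss. Here the mollifier is replaced by the
reciprocal of an outer function, whose coefficients never have to be computed.
We describe the idea for polynomials before stating the results.

\subsection{A model with equally spaced zeros}

Let $P$ be a polynomial of degree $N$, with $P(0)\ne0$, whose zeros are
symmetric under reflection in the unit circle. On the circle
$\Re(zP'/P)=N/2$, so
\[
f(z)=\frac{zP'(z)}{NP(z)-zP'(z)}=\sum_{k\ge1}f_kz^k
\]
has modulus $1$ there. If $P$ has zeros off the circle, the series may converge
only near the origin. Nevertheless,
\begin{equation}\label{e:poly}
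\sum_{P'(w)=0}\min\bigl(1,|w|^{2N}\bigr)\le\sum_{k<N}(N-k)|f_k|^2 .
\end{equation}

To see this, write $E_n(h)=\sum_{k\le n}|h_k|^2$ for a power series $h$. If
$|w|<1$, multiplying $h$ by $(z-w)/(1-\bar wz)$ lowers $E_n(h)$ by exactly
$(1-|w|^2)|\psi_n|^2$, where $\psi=h/(1-\bar wz)$. In particular a Blaschke
product never raises $E_n$. Now $f=\Theta/\Psi$, where $\Theta$ and $\Psi$ are
the Blaschke products formed from the zeros of the numerator and denominator in
the disc. Hence $E_n(\Theta)\le E_n(f)$. On the other hand, build $\Theta$ from
$1$ one factor at a time. The factor at $w$ lowers $\sum_{n<N}E_n$ by at most
\[
(1-|w|^2)\,E_{N-1}\bigl(1/(1-\bar wz)\bigr)=1-|w|^{2N}.
\]
Since $zP'$ has $N$ zeros, these two facts give~\eqref{e:poly}.

Equally spaced zeros give equality. If $P=1+z^N$, then $f=z^N$ and both sides
vanish. If $N$ is even and $P=(1+z^{N/2})^2$, then $f=z^{N/2}$ and both sides
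are $N/2$.

For the zeta function, the right side of~\eqref{e:poly} becomes an elementary
sum over $n\le T$. Its value is expressed by
\begin{align}
W(\alpha)&=\sum_{k\ge1}\frac{k!}{(2k)!}\,\alpha^{2k},\\
\kappa&=\int_0^1W(\alpha)\,d\alpha
=\frac16+\frac1{60}+\frac1{840}+\frac1{15120}+\cdots=0.18459\ldots.
\end{align}
Our main result is the following.

\begin{theorem}\label{t:main}
We have
\[
\limsup_{J\to\infty}\frac1J\sum_{j\le J}\min\bigl(1,e^{-2\lambda_j'}\bigr)\le\kappa .
\]
\end{theorem}

The same construction handles the weight that occurs in Littlewood's lemma. Put
\begin{equation}
\Phi(a)=e^{-2a}+2a\int_0^1e^{-2a\alpha}W(\alpha)\,d\alpha .
\end{equation}

\begin{theorem}\label{t:loss}
For every $a>0$,
\begin{equation}\label{e:min}
\liminf_{J\to\infty}\frac1J\sum_{j\le J,\ \lambda_j'>0}\min(\lambda_j',a)
\ge-\tfrac12\log\Phi(a).
\end{equation}
Consequently the loss in Levinson's method satisfies
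\begin{equation}\label{e:loss}
\limsup_{J\to\infty}\frac1J\sum_{j\le J,\ 0\le\lambda_j'\le a}(a-\lambda_j')
\le a+\tfrac12\log\Phi(a).
\end{equation}
\end{theorem}

The right side of~\eqref{e:loss} is $\kappa a+O(a^2)$ as $a\to0$. As
$a\to\infty$ the right side of~\eqref{e:min} is $\log2a+o(1)$. This agrees to
leading order with Mezzadri's prediction~\cite{Mez} that a proportion about
$1/a$ of the $\lambda_j'$ exceed~$a$.

Let $N_0^s(T)$ count the simple zeros of $\zeta$ on the critical line with
ordinate in $(0,T]$.

\begin{corollary}\label{c:main}
For every $a\ge0$ we have $m^+(a)\le\kappa e^{2a}$. Also $m^+(\frac12)<0.44$
and $m^+(1)<0.63$. Moreover,
\begin{equation}\label{e:simple}
N_0^s(T)\ge\bigl(1-2\kappa+o(1)\bigr)N(T)
+2\sum_{\gamma_j'\le T,\ \beta_j'>1/2}e^{-2\lambda_j'},
\end{equation}
where $1-2\kappa=0.6308\ldots$.
\end{corollary}

We know of no earlier bounds of this strength for $m^+(a)$ at moderate $a>0$,
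even on RH. They count all zeros of $\zeta'$. As Farmer and Ki point out, a zero
of $\zeta'$ near the line need not come from a close pair of zeros of $\zeta$,
so an upper bound for close pairs would not by itself suffice.

The results fall short in two respects. First, they do not produce gaps smaller
than half the mean spacing, which was the goal in~\cite{FK}. Bondarenko and
Heap~\cite{BH} have reached one half on RH, and Landau--Siegel zeros have been
excluded by other means~\cite{O}. Second, $63\%$ is a record only for Levinson's
method. The argument in Alp\"oge and Furman~\cite{AF}, which uses Weil's
Hermitian form, gives $67.25\%$, since refined to $67.35\%$~\cite{Kn}. It also
gives $m^+(0)\le\frac16$, which is better than our bound at the endpoint $a=0$.
The new information here concerns the zeros of $\zeta'$ to the right of the
line. By~\eqref{e:simple}, any lower bound for their number would add directly
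to the count of critical zeros.

The function theory we use is classical. Inequality~\eqref{e:poly} is a
quantitative relative of the Schur--Cohn test~\cite{Co}, and $f=\Theta/\Psi$ is
the Kre\u{\i}n--Langer factorization. Lemma~\ref{l:delay} goes back to Schur and
is known in signal processing as the energy delay theorem. Our window function
is Gallagher's~\cite{Ga}. Sums like the one in Proposition~\ref{p:sum} were
evaluated by Farmer, Gonek and Lee~\cite{FGL}. The plan of combining a mean
square of length $T$ with an inequality that survives zeros off the line is
taken from~\cite{AF}.

Section~\ref{s:proof} proves the results above, subject to two estimates that
are established in Section~\ref{s:tech}.

\section{Proof of Theorems~\ref{t:main} and~\ref{t:loss}}\label{s:proof}

Let $T$ be large. Throughout,
\[
L=\log T,\qquad H=T/L,\qquad X=\log H,\qquad s=\tfrac12+z .
\]
The analogue of the quotient in the introduction is
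\begin{equation}\label{e:f}
f(z)=\frac{-\zeta'(s)}{L\zeta(s)+\zeta'(s)}=\sum_{n\ge2}\frac{b(n)}{n^s},
\qquad
b(n)=\sum_{k\ge1}\frac{\Lambda^{*k}(n)}{L^k},
\end{equation}
where $\Lambda^{*k}$ is the $k$-fold Dirichlet convolution of the von Mangoldt
function. This is a geometric series in $-\zeta'/(L\zeta)$, and it converges
absolutely for $\Re s\ge2$. The denominator of $f$ is, up to a constant factor,
Levinson's function.

There are three steps. We first write $f=\Theta/\Psi$, where $\Theta$ and $\Psi$
are bounded by $1$ and $\Theta$ vanishes at the zeros of $\zeta'$. Next we show
that the coefficients $b(n)$ bound the low frequency part of $\Theta$, whatever
$\Psi$ may be. Finally we show that this forces $\Theta$ to have many zeros.

We need the mean square of the $b(n)$, and the fact that $|f|$ is seldom much
less than $1$ on the critical line. Put
\begin{equation}
S(x)=\sum_{n\le e^x}\frac{b(n)^2}{n},
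\qquad
\omega(t)=\log^+\frac1{|f(it)|}.
\end{equation}

\begin{proposition}\label{p:sum}
For each fixed $\alpha\in[0,1]$ we have $S(\alpha L)\le W(\alpha)+o(1)$ as
$T\to\infty$.
\end{proposition}

\begin{proposition}\label{p:omega}
We have $\int_\R\omega(t)\,dt\ll T/L$.
\end{proposition}

The proofs are in Sections~\ref{s:sum} and~\ref{s:omega}.

\subsection{An outer function in place of the mollifier}

We use the canonical factorization and the Paley--Wiener theorem in the
half-plane $\Re z>0$; see~\cite[Chapter II]{Gar}. By a \emph{Schur function} we
mean an analytic function there of modulus at most~$1$. Write
$p_\eta(t)=\eta/(\pi(\eta^2+t^2))$ for the Poisson kernel.

The functions
\[
F_1(z)=-\frac{(s-1)^2}{s^4}\,\zeta'(s),
\qquad
F_2(z)=\frac{(s-1)^2}{s^4}\bigl(L\zeta(s)+\zeta'(s)\bigr)
\]
are bounded and analytic in $\Re z\ge0$. Let $R$ be the outer function with
boundary modulus $\max(|F_1|,|F_2|)$. It exists because this maximum is bounded
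and is at least $|F_1|$. Set
\begin{equation}
\Theta=F_1/R,\qquad \Psi=F_2/R .
\end{equation}
Each is an inner function times an outer function of boundary modulus at
most~$1$. So both are Schur functions, and
\begin{equation}\label{e:factor}
\Theta=\Psi f,\qquad |\Theta(it)|=e^{-\omega(t)}\quad\text{for almost all }t .
\end{equation}

Since $F_1$ is analytic across the imaginary axis, its inner factor has no
singular measure on that axis. Therefore
\begin{equation}\label{e:U}
\Theta=BU,\qquad \log|U(\eta+it)|=-c\eta-(p_\eta*\omega)(t)\quad(\eta>0).
\end{equation}
Here $c\ge0$ is an absolute constant, because $F_1$ does not depend on $T$, and
$U$ is a Schur function. The function $B$ is the Blaschke product with zeros
\[
w=\delta+i\gamma',\qquad \delta=\beta'-\tfrac12,
\]
where $\beta'+i\gamma'$ runs over all zeros of $\zeta'$ with $\beta'>\frac12$.
These have $\beta'<3$ by~\cite[Theorem 11.5(C)]{Ti}. By Theorem~\ref{t:LM} and
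symmetry, $O(\log(|t|+2))$ of them have $|\gamma'-t|\le1$. Hence, if $d_w$ is
the distance from $\gamma'$ to $[T,2T]$, then for $1\le\Delta\le T$,
\begin{equation}\label{e:far}
\sum_{d_w\ge\Delta}\int_T^{2T}\frac{dt}{(t-\gamma')^2}
=\sum_{d_w\ge\Delta}\frac{T}{d_w(d_w+T)}\ll L\log\frac{2T}{\Delta}.
\end{equation}

\subsection{Upper bound for the energy of $\Theta$}

Suppose $F(z)=\int_0^\infty\varphi(y)e^{-zy}\,dy$ for $\Re z>r$, where $r\ge0$
and $e^{-ry}\varphi(y)\in L^2(0,\infty)$. Define the energy of $F$ up to $x$,
and its integral, by
\begin{equation}
E_x(F)=\int_0^x|\varphi(y)|^2\,dy,\qquad I(F)=\int_0^XE_x(F)\,dx .
\end{equation}
Such $F$ form the Hardy space of the half-plane $\Re z>r$, which we denote by
$\mathcal H_r$. For $F\in\mathcal H_0$ and $\eta\ge0$, Plancherel's theorem
reads
\begin{equation}\label{e:planch}
\frac1{2\pi}\int_\R|F(\eta+it)|^2\,dt=\int_0^\infty e^{-2\eta y}|\varphi(y)|^2\,dy .
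\end{equation}

\begin{lemma}\label{l:delay}
If $F\in\mathcal H_r$ and $V$ is a Schur function, then $E_x(VF)\le E_x(F)$ for
all $x\ge0$.
\end{lemma}

\begin{proof}
Cut $\varphi$ at $x$ to write $F=F_0+e^{-xz}F_*$, with $F_0\in\mathcal H_0$ and
$F_*\in\mathcal H_r$. Since $VF_*\in\mathcal H_r$, the function $e^{-xz}VF_*$ is
the transform of a function supported in $[x,\infty)$. Using~\eqref{e:planch}
with $\eta=0$, we get
\[
E_x(VF)=E_x(VF_0)\le E_\infty(VF_0)\le E_\infty(F_0)=E_x(F).\qedhere
\]
\end{proof}

The lemma allows $F$ to have poles in $0<\Re z<r$. This is why RH is not needed.

To localize at height $\tau$, let $g_\tau(y)=\sqrt H\,e^{i\tau y}$ for
$0\le y<1/H$, and $g_\tau(y)=0$ otherwise. Its transform is
\[
G_\tau(z)=\sqrt H\,\frac{1-e^{-(z-i\tau)/H}}{z-i\tau}.
\]
We have $E_\infty(G_\tau)=1$, and for $\eta\ge0$,
\begin{equation}\label{e:G}
|G_\tau(\eta+it)|^2\le\min\Bigl(\frac1H,\frac{4H}{(t-\tau)^2}\Bigr)
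\le5\pi\,p_H(t-\tau).
\end{equation}
Write $|G_\tau(\eta+it)|^2=2\pi K_\eta(t-\tau)$. By~\eqref{e:planch},
\begin{equation}\label{e:K}
e^{-2\eta/H}\le\int_\R K_\eta(u)\,du\le1 .
\end{equation}

\begin{lemma}\label{l:energy}
For every real $\tau$ and every $x\in[0,X]$ we have
$E_x(\Theta G_\tau)\le S(x)$.
\end{lemma}

\begin{proof}
By~\eqref{e:f}, the function $fG_\tau$ lies in $\mathcal H_2$ and is the
transform of
\[
\sum_{n\ge2}\frac{b(n)}{\sqrt n}\,g_\tau(y-\log n).
\]
Only the terms with $n\le e^x\le H$ meet $[0,x]$. They have disjoint supports,
because $\log n-\log(n-1)\ge1/n\ge1/H$. Hence $E_x(fG_\tau)\le S(x)$. Now use
\eqref{e:factor} and Lemma~\ref{l:delay} with $V=\Psi$.
\end{proof}

Since $S(\alpha L)\le S(L)\ll1$ for $\alpha\le1$, we may integrate
Proposition~\ref{p:sum} over $\alpha$. Thus, uniformly in $\tau$,
\begin{equation}\label{e:upper}
I(\Theta G_\tau)\le(\kappa+o(1))L .
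\end{equation}
By contrast $I(G_\tau)\sim L$. The next lemma shows that the factor $U$ is not
responsible for the drop.

\begin{lemma}\label{l:U}
We have $\int_T^{2T}I(UG_\tau)\,d\tau\ge(1-o(1))TL$.
\end{lemma}

\begin{proof}
Let $UG_\tau$ be the transform of $\varphi_\tau$, and take $\eta=1/L$.
By~\eqref{e:U},
\[
|U(\eta+it)|^2\ge1-2c\eta-2(p_\eta*\omega)(t).
\]
Multiply by $K_\eta(t-\tau)$ and integrate. By~\eqref{e:planch}, \eqref{e:K} and
Proposition~\ref{p:omega},
\begin{align*}
\int_T^{2T}\!\!\int_0^\infty e^{-2y/L}|\varphi_\tau(y)|^2\,dy\,d\tau
&\ge Te^{-2\eta/H}(1-2c\eta)-2\int_\R\omega(t)\,dt\\
&=(1-o(1))T .
\end{align*}
Since $X\ge L/2$, convexity gives $\max(1-y/X,0)\ge2e^{-2y/L}-1$ for $y\ge0$.
Also $\int|\varphi_\tau|^2\le1$. Therefore
\[
I(UG_\tau)=\int_0^X(X-y)|\varphi_\tau(y)|^2\,dy
\ge X\Bigl(2\int_0^\infty e^{-2y/L}|\varphi_\tau(y)|^2\,dy-1\Bigr).
\]
Integrate over $\tau$ and use $X\sim L$.
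\end{proof}

\subsection{The energy removed by each zero}

For a zero $w=\delta+i\gamma'$ of $B$, define
\begin{equation}
e_w(\tau)=2\delta\,E_X\Bigl(\frac{G_\tau}{z+\bar w}\Bigr).
\end{equation}

\begin{lemma}\label{l:blaschke}
For every real $\tau$ we have
$I(UG_\tau)-I(\Theta G_\tau)\le\sum_we_w(\tau)$.
\end{lemma}

\begin{proof}
Let $F\in\mathcal H_0$ be the transform of $\varphi$. Then $F/(z+\bar w)$ is the
transform of
\[
\psi(x)=\int_0^xe^{-\bar w(x-y)}\varphi(y)\,dy ,
\]
which satisfies $\psi(0)=0$ and $\psi'=\varphi-\bar w\psi$ almost everywhere.
The Blaschke factor at $w$ is
\[
B_w(z)=\frac{z-w}{z+\bar w}=1-\frac{2\delta}{z+\bar w},
\]
so $B_wF$ is the transform of $\varphi-2\delta\psi$. Now
\[
|\varphi|^2-|\varphi-2\delta\psi|^2
=4\delta\Re(\varphi\bar\psi)-4\delta^2|\psi|^2=2\delta\,(|\psi|^2)' .
\]
Integrating twice gives
\begin{equation}\label{e:onestep}
I(F)-I(B_wF)=2\delta\,E_X\Bigl(\frac{F}{z+\bar w}\Bigr).
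\end{equation}
If $F=VG_\tau$ with $V$ a Schur function, then by Lemma~\ref{l:delay} the right
side is at most $e_w(\tau)$.

Start from $F=UG_\tau$, insert the factors of $B$ one at a time, and
sum~\eqref{e:onestep}. Constants of modulus $1$ do not affect $I$. The
normalized partial products of $B$, multiplied by $UG_\tau$, converge pointwise
to $BUG_\tau$, and they all have the same norm as this limit. So they converge
in $\mathcal H_0$. Since $I$ is continuous on $\mathcal H_0$, the lemma follows.
\end{proof}

\begin{lemma}\label{l:ew}
We have
\[
\int_\R e_w(\tau)\,d\tau\le2\pi(1-T^{-2\delta}),
\qquad
e_w(\tau)\ll\frac{H}{(\tau-\gamma')^2}.
\]
\end{lemma}

\begin{proof}
The function $G_\tau/(z+\bar w)$ is the transform of
\[
\psi_\tau(x)=\sqrt H\int_0^{\min(x,1/H)}e^{i\tau y}e^{-\bar w(x-y)}\,dy .
\]
By Plancherel's theorem in the variable $\tau$,
\begin{align*}
\int_\R e_w(\tau)\,d\tau
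&=4\pi\delta H\int_0^{1/H}\!\!\int_y^Xe^{-2\delta(x-y)}\,dx\,dy\\
&\le2\pi(1-e^{-2\delta X}).
\end{align*}
As $X\le L$, this is the first bound. For the second, replace $E_X$ by
$E_\infty$ and use~\eqref{e:planch} and~\eqref{e:G}:
\[
e_w(\tau)\le\int_\R|G_\tau(it)|^2p_\delta(t-\gamma')\,dt
\le5\pi\,p_{H+\delta}(\tau-\gamma').\qedhere
\]
\end{proof}

We can now prove Theorem~\ref{t:main}. Integrate Lemma~\ref{l:blaschke} over
$T\le\tau\le2T$. By~\eqref{e:upper} and Lemma~\ref{l:U}, the left side is at
least $(1-\kappa-o(1))TL$.

On the right side, the zeros with $d_w\ge H$ contribute
$\ll HL\log L=T\log L$, by~\eqref{e:far} and the second bound of
Lemma~\ref{l:ew}. There are $O(HL)=O(T)$ other zeros with
$\gamma'\notin(T,2T]$, and each contributes at most $2\pi$. For the remaining
zeros we use the first bound of Lemma~\ref{l:ew}. The result is
\begin{equation}
\sum_{\substack{T<\gamma'\le2T\\ \beta'>1/2}}\bigl(1-T^{1-2\beta'}\bigr)
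\ge(1-\kappa-o(1))\frac{TL}{2\pi}.
\end{equation}
Subtracting this from $N_1(2T)-N_1(T)\sim TL/2\pi$ gives
\begin{equation}\label{e:dyadic}
\sum_{T<\gamma'\le2T}\min\bigl(1,T^{1-2\beta'}\bigr)
\le(\kappa+o(1))\frac{TL}{2\pi}.
\end{equation}
Replacing $(\beta'-\frac12)L$ by $(\beta'-\frac12)\log\gamma'$ changes each term
by $O(1/L)$. We then sum~\eqref{e:dyadic} over dyadic intervals. Since
$N_1(\gamma_J')\sim J$ by Theorem~\ref{t:LM}, this proves
Theorem~\ref{t:main}.

\subsection{Bounding the loss}

We turn to Theorem~\ref{t:loss}. Fix $a>0$ and put $\eta=a/L$. Implied constants
may now depend on $a$.

By~\eqref{e:planch} and integration by parts,
\[
\int_\R K_\eta(t-\tau)|\Theta(\eta+it)|^2\,dt
=2\eta\int_0^\infty e^{-2\eta x}E_x(\Theta G_\tau)\,dx .
\]
Use Lemma~\ref{l:energy} for $x\le X$, and the bound $E_x(\Theta G_\tau)\le1$
for $x>X$. By Proposition~\ref{p:sum} the right side is at most $\Phi(a)+o(1)$,
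uniformly in $\tau$.

Integrate over $T\le\tau\le2T$. By~\eqref{e:G} and~\eqref{e:K}, we have
$\int_T^{2T}K_\eta(t-\tau)\,d\tau=1-o(1)$ whenever $t\in[T,2T]$ is at distance
at least $T/\sqrt L$ from the endpoints. Since $|\Theta|\le1$, it follows that
\begin{equation}
\frac1T\int_T^{2T}|\Theta(\eta+it)|^2\,dt\le\Phi(a)+o(1).
\end{equation}
By concavity of the logarithm, the mean of $-\log|\Theta(\eta+it)|$ over
$[T,2T]$ is at least $-\frac12\log\Phi(a)-o(1)$. The mean of
$-\log|U(\eta+it)|$ is $O(1/L)$, by~\eqref{e:U} and Proposition~\ref{p:omega}.
Hence
\begin{equation}\label{e:jensen}
\sum_w\int_T^{2T}-\log|B_w(\eta+it)|\,dt
\ge\bigl(-\tfrac12\log\Phi(a)-o(1)\bigr)T .
\end{equation}

The integrand is
\[
\frac12\log\frac{(\delta+\eta)^2+(t-\gamma')^2}{(\delta-\eta)^2+(t-\gamma')^2}.
\]
It is positive, it is at most $2\delta\eta/(t-\gamma')^2$, and its integral over
$\R$ is $2\pi\min(\delta,\eta)$. By~\eqref{e:far}, the zeros with $d_w\ge1$
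contribute $O(L)$ to~\eqref{e:jensen}. The $O(L)$ other zeros with
$\gamma'\notin(T,2T]$ contribute $O(1)$. Multiplying by $L/2\pi$, we obtain
\[
\sum_{\substack{T<\gamma'\le2T\\ \beta'>1/2}}\min\bigl((\beta'-\tfrac12)L,a\bigr)
\ge\bigl(-\tfrac12\log\Phi(a)-o(1)\bigr)\frac{TL}{2\pi}.
\]
As before, this gives~\eqref{e:min}. Subtracting both sides of~\eqref{e:min}
from $a$, and discarding the zeros with $\lambda_j'<0$, gives~\eqref{e:loss}.
Theorem~\ref{t:loss} is proved.

\subsection{Proof of Corollary~\ref{c:main}}

Each zero with $\lambda_j'\le a$ contributes at least $e^{-2a}$ to the sum in
Theorem~\ref{t:main}. So $m^+(a)\le\kappa e^{2a}$.

Next let $0<a<a_1$. Then $\min(\lambda_j',a_1)$ is at most $a$ if
$\lambda_j'\le a$, and at most $a_1$ otherwise. So~\eqref{e:min} gives
\[
m^+(a)\le\frac{a_1+\frac12\log\Phi(a_1)}{a_1-a}.
\]
Termwise integration gives $\Phi(\frac32)<0.119$ and $\Phi(3)<0.030$. Taking
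$(a,a_1)=(\frac12,\frac32)$ and $(1,3)$ yields $m^+(\frac12)<0.44$ and
$m^+(1)<0.63$.

For~\eqref{e:simple} we argue as Heath-Brown does in~\cite{HB}. A zero of
$\zeta$ on the critical line of multiplicity $m\ge2$ is a zero of $\zeta'$ of
multiplicity $m-1\ge m/2$. The number of zeros of $\zeta$ off the line is
$2N^-(T)=2N_1^-(T)+O(\log T)$. Therefore
\[
N(T)-N_0^s(T)\le2\,\#\{j:\gamma_j'\le T,\ \beta_j'\le\tfrac12\}+O(\log T).
\]
By Theorem~\ref{t:main}, and since $N_1(T)\sim N(T)$, the set on the right has
at most
\[
(\kappa+o(1))N(T)-\sum_{\gamma_j'\le T,\ \beta_j'>1/2}e^{-2\lambda_j'}
\]
elements. This proves the corollary.

\section{Proofs of technical results}\label{s:tech}

It remains to establish Propositions~\ref{p:sum} and~\ref{p:omega}.

\subsection{Proof of Proposition~\ref{p:sum}}\label{s:sum}

Write $\|h\|^2=\sum_{n\le T^\alpha}h(n)^2/n$, so that $S(\alpha L)=\|b\|^2$.
The letter $q$ denotes a prime power $p^v$, so $\Lambda(q)=v^{-1}\log q$.

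If $\Lambda^{*k}(n)\ne0$, then $n$ has at most $k$ distinct prime factors. So
the sum of $(v_1\cdots v_k)^{-2}$ over all factorizations $n=q_1\cdots q_k$ is
at most $(k\zeta(2))^k$. By Cauchy's inequality,
\begin{equation}\label{e:cs}
\Lambda^{*k}(n)^2\le(2k)^k\sum_{q_1\cdots q_k=n}\ \prod_{i=1}^k\log^2q_i .
\end{equation}

\medskip
\noindent{\bf Large $k$.}
We may assume $k\le2L$, since otherwise $\Lambda^{*k}(n)=0$ for $n\le T$.
Chebyshev's estimate gives $\sum_qq^{-1-\epsilon}\log^2q\ll\epsilon^{-2}$ for
$0<\epsilon\le2$. Take $\epsilon=k/L$, so that $1\le e^kn^{-\epsilon}$ for
$n\le T$. Then~\eqref{e:cs} gives
\[
\frac{\|\Lambda^{*k}\|^2}{L^{2k}}
\le\frac{(2ek)^k}{L^{2k}}\Bigl(\sum_q\frac{\log^2q}{q^{1+\epsilon}}\Bigr)^k
\le\Bigl(\frac Ck\Bigr)^k
\]
with $C$ absolute. By the triangle inequality, the terms $k>k_0$ of $b$ have
norm at most $\sum_{k>k_0}(C/k)^{k/2}$. This tends to $0$ as $k_0\to\infty$,
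uniformly in $T$.

\medskip
\noindent{\bf Fixed $k$, and $n$ not squarefree.}
In every factorization in~\eqref{e:cs}, either some $q_i$ is not prime or two of
the $q_i$ are the same prime. We have
\[
\sum_{q\text{ not prime}}\frac{\log^2q}{q}\ll1,\qquad
\sum_p\frac{\log^4p}{p^2}\ll1,\qquad
\sum_{q\le T}\frac{\log^2q}{q}\ll L^2 .
\]
So these $n$ contribute $O_k(L^{-2})$ to $\|\Lambda^{*k}\|^2/L^{2k}$.

\medskip
\noindent{\bf Fixed $k$, and $n$ squarefree.}
If $n$ is a product of $k$ distinct primes, then
$\Lambda^{*k}(n)=k!\prod_{p\mid n}\log p$, and $\Lambda^{*l}(n)=0$ for
$l\ne k$. So there are no cross terms, and these $n$ contribute at most
\begin{equation}\label{e:sqfree}
k!\sum_{p_1\cdots p_k\le T^\alpha}\ \prod_{i=1}^k\frac{\log^2p_i}{p_iL^2}
\end{equation}
to $\|b\|^2$, the sum being over ordered $k$-tuples. Give the point
$(\log p)/L$ the mass $(\log p)^2/(pL^2)$. By Mertens' theorem this measure
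converges weakly to $u\,du$ on $[0,1]$. Hence~\eqref{e:sqfree} tends to
\[
k!\int_{\substack{u_1,\dots,u_k\ge0\\ u_1+\dots+u_k\le\alpha}}
u_1\cdots u_k\,du_1\cdots du_k=\frac{k!}{(2k)!}\,\alpha^{2k}.
\]

\medskip
Together the three cases give
\[
\limsup_{T\to\infty}\|b\|\le W(\alpha)^{1/2}+\sum_{k>k_0}(C/k)^{k/2}.
\]
Letting $k_0\to\infty$ proves Proposition~\ref{p:sum}.

\subsection{Proof of Proposition~\ref{p:omega}}\label{s:omega}

Write $\zeta(\frac12+it)=e^{-i\vartheta(t)}Z(t)$, where $Z$ is Hardy's
real-valued function~\cite[\S4.17]{Ti}, and put $\ell(t)=2\vartheta'(t)$. The
function $\ell$ is real analytic, and by Stirling's formula
\[
\ell(t)=\log\frac{|t|}{2\pi}+O\Bigl(\frac1{|t|}\Bigr)\qquad(|t|\ge1).
\]
Away from the zeros of $Z$, logarithmic differentiation gives
\[
-\frac{\zeta'}{\zeta}(\tfrac12+it)=\tfrac12\ell+iY,
\]
where $Y=Z'/Z$ is real. Hence, for almost all $t$,
\[
\frac1{|f(it)|^2}=\frac{(L-\frac12\ell)^2+Y^2}{(\frac12\ell)^2+Y^2}
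\le\max\Bigl(1,\Bigl(\frac{2L}{\ell}-1\Bigr)^2\Bigr).
\]
That is, $\omega(t)\le\log^+|2L/\ell(t)-1|$.

For $|t|\ge7T$ we have $\ell(t)\ge L$, so $\omega(t)=0$. For
$\sqrt T\le|t|\le7T$ we have $\ell(t)\ge L/3$ and
$L-\ell(t)\le\log(7T/|t|)$. So $\omega(t)\le6L^{-1}\log(7T/|t|)$, and this range
contributes $O(T/L)$. For $|t|\le\sqrt T$ we use
\[
\omega(t)\le\log3L+\log^+\frac1{|\ell(t)|}.
\]
The last term has compact support and only logarithmic singularities, so it is
integrable over $\R$. This range therefore contributes $O(\sqrt T\log L)$, and
Proposition~\ref{p:omega} follows.

\end{document}
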